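# A quasipolynomial inverse theorem for the Gowers norms on all abelian groups of bounded exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the inverse theorem for every Gowers norm, with quasipolynomial bounds, on all finite abelian groups of bounded exponent. This includes $\mathbb F_2^n$ and all other low-characteristic cases. We also bound the rank of a non-classical polynomial by a polynomial in its analytic rank.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$, $\partial_hP(x)=P(x+h)-P(x)$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. For a tuple $h$, the symbols $\partial_h,\Delta_h$ denote iterated derivatives. A map $P$ between abelian groups is a *polynomial of degree at most $d$* if $\partial_{h_1}\cdots\partial_{h_{d+1}}P=0$ identically. The Gowers norms are defined by
$$\|f\|_{U^k}^{2^k}=\mathbb E_{x\in G,\,h\in G^k}\Delta_hf(x).$$
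An *$m$-group* is an abelian group $G$ with $mG=0$.

**Theorem 1.** For all $k\ge1$ and $m\ge2$ there is $C=C(k,m)$ with the following property. Let $G$ be a finite $m$-group, and let $f:G\to\mathbb C$ satisfy $|f|\le1$ and $\|f\|_{U^{k+1}}\ge\delta$. Then there is a polynomial $P:G\to\mathbb T$ of degree at most $k$ with
$$|\mathbb E_x f(x)e(-P(x))|\ge\exp\big(-C\log^C(2/\delta)\big).$$

**Theorem 2.** For all $K,m\ge2$ there is $C=C(K,m)$ with the following property. Let $G$ be a finite $m$-group and $P:G\to\mathbb T$ a polynomial of degree at most $K$. If $\|e(P)\|_{U^K}\ge2^{-r}$ with $r\ge2$, then $P$ is a function of at most $r^C$ polynomials $G\to\mathbb T$ of degree less than $K$.

### Previous results

The qualitative inverse theorem on $\mathbb F_p^n$ is due to Bergelson, Tao and Ziegler [BTZ, TZ]. Jamneshan, Shalom and Tao [JST] extended it to bounded exponent. Candela, González-Sánchez and Szegedy [CGS2], building on their theory of free nilspaces [CGS1], proved the Jamneshan–Tao conjecture [JT] for all finite abelian groups. These proofs give no explicit bounds.

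The best quantitative results in bounded exponent were as follows.

- For $U^3$ and $U^4$ on $\mathbb F_p^n$, polynomial bounds are due to Gowers, Green, Manners and Tao [GGMT] and to Green and Peluse [GP], respectively.
- For $U^{k+1}$ on $\mathbb F_p^n$ with $p>k$, Milićević [M5] proved quasipolynomial bounds, improving on Gowers and Milićević [GM].
- For $U^5$ and $U^6$ on $\mathbb F_2^n$, and for $U^4$ on $(\mathbb Z/2^d)^n$, Milićević [M3, M4] proved explicit bounds.

To my knowledge, no explicit bound was known for $U^7(\mathbb F_2^n)$ or for $U^5((\mathbb Z/4)^n)$. Theorem 1 covers every $k$ and $m$, with a bound of the shape that Leng, Sah and Sawhney [LSS] obtained in the integers. It is a quantitative form of the Jamneshan–Tao conjecture in bounded exponent. It does not give polynomial bounds or uniformity in $m$.

Theorem 2 was proved qualitatively on $\mathbb F_p^n$ in [TZ], and with polynomial bounds for $p>K$ in [Ja, M1].

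### Method

The usual argument finds an approximately symmetric multilinear form, symmetrises it and integrates it. In low characteristic such a form can be far from every symmetric form [M2]. We therefore proceed in two different steps.

First we prove correlation with a polynomial of *some* bounded degree (Sections 3–5). The main tool parametrises any level set of $r$ polynomials by a polynomial map whose degree does not depend on $r$, with almost no loss of relative density. We combine it with the observation that iterated dual functions remain structured after polynomial substitutions.

Then we lower the degree using Theorem 2. To prove that theorem (Section 6), we express $P$ as the pullback of a quasisymmetric polynomial on an infinite power of a small group. There the qualitative inverse theorem yields an exact identity, so its ineffective constants never enter the bounds.

## 2. Preliminaries

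"Bounded" and $O(1)$ allow dependence on $m$, on the degrees involved and on other bounded quantities. The parameter $r$ is an integer with $r\ge2$. A quantity is *$c$-large* if it is at least $\exp(-C\log^C(2/c))$ for a bounded $C$. This notion is stable under a bounded number of iterations.

### Polynomials

**(P1)** If $\deg P\le d$, then
$$P(x_1+\dots+x_n)=\sum_{|I|\le d}\Big(\prod_{i\in I}\partial_{x_i}\Big)P(0).$$
Conversely, if $P(x_1+\dots+x_{d+1})$ is a sum of functions of at most $d$ of the variables, then $\deg P\le d$. Hence degree bounds multiply under composition and add under multi-additive maps. If $\deg P\le d$, then $d^dP(h)=\partial_{h_1}\cdots\partial_{h_d}P(x)$ is multi-additive and independent of $x$.

**(P2)** A polynomial of degree at most $d$ on an $m$-group with $n$ generators is determined by its values at $(n+1)^d$ fixed points. If $mh=0$, then $(1+\partial_h)^m=1$ gives $m^d\partial_hP=0$. In particular, a polynomial from a finite group to a $p$-primary group depends only on the $p$-primary component.

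**(P3)** Every map from $\mathbb Z/p^a$ to a $p^b$-group is a polynomial of degree less than $bp^a$, because $\partial_1^{p^a}\equiv0\pmod p$. Treating each cyclic factor of prime-power order separately, we see that every surjective homomorphism of finite $m$-groups has a polynomial section of bounded degree.

**(P4)** A nonzero polynomial of degree at most $d$ on a finite group is nonzero on a proportion at least $2^{-d-1}$ of points. To see this, take a random $(d+1)$-cube through a point where it is nonzero.

### Cauchy–Schwarz inequalities

**(C1)** If $|b_i|\le1$ and $b_i$ does not depend on $x_i$, then $|\mathbb E\,F(x_1,\dots,x_d)\prod_i b_i|\le\|F\|_\square$, the box norm. The box norm of $g(x_1+\dots+x_d)$ is $\|g\|_{U^d}$. For multi-additive $\alpha$ we have $\|e(\alpha)\|_\square^{2^d}=\mathbb E\,e(\alpha)$. A subset of density $c$ in a $d$-fold product contains a proportion at least $c^{2^d}$ of the boxes $\prod_i\{x_i,x_i'\}$.

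**(C2)** For a homomorphism $\iota:W\to X$ and $h\in X^j$, the Gowers–Cauchy–Schwarz and Hölder inequalities give
$$\big|\mathbb E_{x\in X,\,w\in W^j}\Delta_{h+\iota w}F(x)\big|\le\mathbb E_x\|F(x+\iota(\cdot))\|_{U^j(W)}^{2^j}.$$

**(C3)** For bi-additive $\beta$ and $|b_i|\le1$,
$$|\mathbb E\, b_1(u)b_2(v)b_3(u+v)e(\beta(u,v))|^8\le\mathbb E\, e(\beta(u,v)-\beta(v,u)).$$
This is the symmetry argument of Green and Tao [GT]: duplicate $v$, substitute $z=u+v+v'$, and apply (C1) in $v,v'$.

### Quoted theorems

**Theorem A** (Balog–Szemerédi–Gowers [Go] combined with [GGMT]). If a finite subset $B$ of an $m$-group has at least $c|B|^3$ additive quadruples, then some coset of a subgroup of order at most $|B|$ contains at least $(c/2)^{O(1)}|B|$ points of $B$.

**Theorem B** ([Ja, M1]). Let $\gamma$ be a multilinear form on a product of $d\ge2$ finite $\mathbb F_p$-spaces, with $\mathbb E\,e(\gamma/p)\ge2^{-r}$. Then $\gamma$ is a sum of $r^{O(1)}$ products $\beta(x_I)\beta'(x_{I^c})$ of multilinear forms, with $\emptyset\ne I\subsetneq[d]$.

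**Theorem C** ([M5, Theorem 4], valid for every prime $p$). Let $V_1,\dots,V_d,H$ be finite $\mathbb F_p$-spaces and let $B\subseteq\prod V_i$ have density $c$. Suppose $\mu:B\to H$ is a Freiman homomorphism in each variable when the others are fixed. Then $\mu$ agrees with a multi-affine map on a subset of $B$ of $c$-large density.

**Theorem D** ([JST, Theorem 1.11]; [TZ] for prime $m$). Theorem 1 holds with some lower bound $\varepsilon(k,m,\delta)>0$.

## 3. Parametrising level sets

**Lemma 3.** Given $m,d$, there is $D=D(m,d)$ with the following property. Let $X,H$ be finite $m$-groups with $|H|\le2^r$. Let $S$ be a nonempty level set of a polynomial $Q:X\to H$ of degree at most $d$. Let $g:X\to[0,\infty)$ be supported on $S$, and let $0<\varepsilon\le1/2$.

Then there are a subgroup $A\le X$ with $\log|A|\le(r/\varepsilon)^{O(1)}$ and a polynomial $a:X\to A$ of degree at most $D$ such that:

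1. $\mathbb E_{x\in X}\,g(x+a(x))\ge(1-\varepsilon)\,\mathbb E_{x\in S}\,g(x)$;
2. $a(x)$ is determined by the tuple $(Q(x+b))_{b\in A}$.

*Proof.* We may assume $S=Q^{-1}(0)$ and $g\neq0$. It suffices to obtain a factor $1-O(\varepsilon)$ in part 1.

By (P2), $Q$ and $S$ split over the primary components of $X$. We can treat these one at a time, averaging the weight over the other components. So assume that $m$ is a prime power.

We induct on $d$. For $d=0$ take $a=0$. Now let $d\ge1$.

*Step 1: a random cube.* For $u\in X^i$ and $q\in H^i$, put
$$S(u,q)=\{x: Q(x+\omega\cdot u)=Q(x)+\omega\cdot q\ \text{ for all }\omega\in\{0,1\}^i\}.$$
We use iterated relative products, as in Host and Kra [HK]. Choose $x\in X$ uniformly. Given $u=(u_1,\dots,u_i)$ and $q=(q_1,\dots,q_i)$, choose a fresh uniform point $x'\in S(u,q)$, and set
$$u_{i+1}=x'-x,\qquad q_{i+1}=Q(x')-Q(x).$$
By induction, conditionally on $(u,q)$ the point $x$ is uniform on $S(u,q)$.

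The law of $(x,u,q)$ is also invariant under each reflection
$$(x,u_l,q_l)\mapsto(x+u_l,-u_l,-q_l).$$
Indeed, the newest reflection exchanges $x$ and $x'$. An older one translates $S(u,q)$ by $u_l$, so it commutes with the sampling step.

*Step 2: sorting the increments.* Choose $n=O(r+\log(1/\varepsilon))$ with $2^r\cos(\pi/m)^n\le\varepsilon/r$. Take $L=(r+1)rn$ empty bins. Put each $q_l$ in turn into the first bin whose contents generate a subgroup not containing $q_l$. If there is no such bin, discard $q_l$.

Each bin receives at most $r$ elements, and the subgroups generated by the bins form a decreasing chain. So at any time some $rn$ bins generate the same subgroup $\Gamma$. Take the first such run of $rn$ bins and divide it into $r$ batches of $n$ bins. Let $J_b$ be the set of indices placed in batch $b$, and put $J=\bigcup_b J_b$. Reflections do not change $\Gamma$ or the $J_b$.

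A nontrivial character of $\Gamma$ is nontrivial on some element of each of these bins. Fourier inversion therefore gives
$$\Pr_{\omega\in\{0,1\}^{J_b}}(\omega\cdot q=y)=\frac{1\pm\varepsilon/r}{|\Gamma|}\qquad(y\in\Gamma).\tag{1}$$
The same estimate follows with $J$ in place of $J_b$.

*Step 3: choosing a cube.* All but at most $rL$ increments are discarded, and a discarded increment lies in the current $\Gamma$. So there is a fixed time $i\le rL/\varepsilon$ such that, with $\Gamma$ and $J$ taken at time $i$,
$$\mathbb E\,g(x)1_{q_{i+1}\in\Gamma}\ge(1-\varepsilon)\mathbb E_Xg.$$
By reflection invariance, we may replace $g(x)$ on the left by
$$\bar g(x)=\mathbb E_{\omega\in\{0,1\}^J}\,g(x+\omega\cdot u).$$
If $\bar g(x)\ne0$ then $Q(x)\in\Gamma$, and in that case $q_{i+1}\in\Gamma$ means $Q(x')\in\Gamma$.

Put $\gamma=\mathbb E_{S(u,q)}\bar g$ and $\pi=\Pr(Q(x')\in\Gamma\mid u,q)$. Since $x,x'$ are conditionally independent,
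$$\mathbb E[\gamma\pi]\ge(1-\varepsilon)\frac{|S|}{|X|}\,\mathbb E_Sg.$$
By reflection invariance again, $x'+\omega\cdot u$ is uniform on $X$ when $\omega$ is uniform in $\{0,1\}^J$. So (1) gives $|S|/|X|\ge(1-\varepsilon)\mathbb E[\pi/|\Gamma|]$. We can therefore fix $(u,q)$ with
$$|\Gamma|\gamma\ge(1-\varepsilon)^2\,\mathbb E_Sg.\tag{2}$$

*Step 4: correcting the value of $Q$.* Write $\Gamma=\bigoplus_{b=1}^r\Gamma_b$ with each $\Gamma_b$ cyclic, possibly trivial. Choose $z_1,\dots,z_r\in\Gamma$ uniformly subject to $\sum z_b=0$. For each $b$ and $y\in\Gamma_b$, choose $\omega_b(y)\in\{0,1\}^{J_b}$ uniformly subject to $\omega_b(y)\cdot q=z_b-y$.

For $\tau=\sum\tau_b\in\Gamma$, put $\omega(\tau)=(\omega_b(\tau_b))_b$. By (1), it equals any given solution of $\omega\cdot q=-\tau$ with probability at least
$$|\Gamma|^{1-r}\prod_b\frac{2^{-|J_b|}|\Gamma|}{1+\varepsilon/r}\ge(1-\varepsilon)|\Gamma|2^{-|J|}.\tag{3}$$
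Embed $\Gamma_b$ in $\mathbb Z/m$. Extend the projection $\Gamma\to\Gamma_b$ to a homomorphism $\kappa_b:H\to\mathbb Z/m$, and extend $\omega_b$ by zero. By (P1) and (P3),
$$a_1(x)=\sum_b\omega_b(\kappa_bQ(x))\cdot u$$
has degree bounded in terms of $m$ and $d$ alone.

For $x\in S(u,q)$, (3) shows that the expectation of $g(x+a_1(x))$ is at least $(1-\varepsilon)|\Gamma|\bar g(x)$. Using (2), fix the random choices so that
$$\mathbb E_{x\in S(u,q)}\,g(x+a_1(x))\ge(1-\varepsilon)^3\,\mathbb E_Sg.$$

*Step 5: induction.* By (P1), $S(u,q)$ is the zero set of
$$Q'(x)=\big(Q(x+\omega\cdot u)-Q(x)-\omega\cdot q\big)_{|\omega|\le d}.$$
This map has degree less than $d$ and at most $(i+1)^d$ components. Apply the induction hypothesis to $Q'$ and the weight $1_{S(u,q)}(x)g(x+a_1(x))$, obtaining $a'$ and $A'$. Then
$$a(x)=a'(x)+a_1(x+a'(x)),\qquad A=A'+\langle u_1,\dots,u_i\rangle$$
satisfy part 1. For part 2, the values of $Q$ on $x+A$ determine those of $Q'$ on $x+A'$. They therefore determine $a'(x)$, and then $Q(x+a'(x))$. ∎

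**Corollary 4.** For $Q,S$ as in Lemma 3, there is a polynomial $a:X\to A$ of degree at most $D(m,d)$, with $\log|A|\le r^{O(1)}$, such that $x+a(x)\in S$ for all $x$. In particular, $S$ has density at least $\exp(-r^{O(1)})$.

*Proof.* Take $g=1_S$ and $\varepsilon=2^{-dD-2}$, and apply (P4) to $Q(x+a(x))$ minus the value of $Q$ on $S$. ∎

The next corollary is a form of the Kaufman–Lovett theorem [KL] with polynomial bounds. Its proof begins with the sampling idea of Bogdanov and Viola [BV].

**Corollary 5.** Let $X$ be a finite $m$-group and let $Q:X\to\mathbb T$ have degree at most $d$. If $|\mathbb E\,e(Q)|\ge2^{-r}$, then $Q$ is a function of $r^{O(1)}$ of its derivatives $\partial_bQ$.

*Proof.* Assume $Q(0)=0$, so that $Q$ takes values in $m^{-d}\mathbb Z/\mathbb Z$. Let $\varepsilon>0$ be a small constant, and choose $h\in X^n$ uniformly.

For fixed $x$, the points $x+\omega\cdot h$ with $0\ne\omega\in\{0,1\}^n$ are uniform and pairwise independent. Thus $\mathbb E_{\omega\ne0}\,e(\partial_{\omega\cdot h}Q(x))$ has mean $e(-Q(x))\,\mathbb E\,e(Q)$ and variance at most $1/(2^n-1)$. By Chebyshev's inequality, for $n=2r+O(1)$ and a suitable $h$, this average determines $Q(x)$ outside a set of density $\varepsilon$.

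By (P1), the average is a function of $\theta(x)=(\partial_{\omega\cdot h}Q(x))_{|\omega|\le d}$. So $Q$ equals a constant $y$ on a proportion at least $1-\varepsilon$ of some level set $S$ of $\theta$.

Apply Lemma 3 to $\theta$ and $g=1_{S\cap\{Q=y\}}$. Then $Q(x+a(x))=y$ with probability at least $1-2\varepsilon$, and hence for all $x$ by (P4). Thus
$$Q(x)=y-\partial_{a(x)}Q(x).$$
By part 2 of Lemma 3, the right side is determined by the polynomial $b\mapsto\partial_bQ(x)$ on $A+\langle h_1,\dots,h_n\rangle$. By (P2), $r^{O(1)}$ values of $b$ suffice. ∎

**Corollary 6.** Let $T=(\mathbb Z/m)^N$ and let $B:T^s\to\mathbb Z/m$ have degree at most $d$. Suppose $n\ge2$ and $N\ge n^{C}$ for a suitable $C=C(m,s,d)$. Then $T^s$ can be partitioned into sets on which $B$ is constant, each a coset of some $W^s$ with $W\le T$ and $W\cong(\mathbb Z/m)^n$.

*Proof.* It suffices to find one such $W$ with $d^dB=0$ on $W^s$. The degree then drops on every coset of $W^s$, and we iterate $d$ times with polynomially related ranks.

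The tuples $v\in T^n$ whose span has this vanishing property form the common zero set of $(sn)^d$ polynomials of degree at most $d$. This set contains $0$. By Corollary 4, there is a subgroup $A\le T$ with $n^{O(1)}$ generators such that every $v\in T^n$ is congruent modulo $A^n$ to such a tuple.

Choose $v_1,\dots,v_n$ linearly independent in $T/(A+pT)$ for every prime $p\mid m$. The corrected tuple then spans a copy of $(\mathbb Z/m)^n$. ∎

## 4. Approximate polynomials

The following signed measure is a "design" of the kind used in Nullstellensatz lower bounds for the pigeonhole principle [BCEIP].

**Lemma 7.** Let $N=K^2$. For every $n$ there is $\nu:[N]^n\to\mathbb Z$ of total mass $1$ whose marginal on any set of at most $K$ coordinates is supported on injective tuples.

*Proof.* We define $\nu_I$ on $[N]^I$ for each $I\subseteq[n]$, starting from $\nu_\emptyset=1$. Given $I$, choose $z\in[N]^I$. If $|I|=s\le K$, take $z$ injective with values in $((s-1)K,sK]$. Set
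$$\nu_I=\sum_{R\subsetneq I}(-1)^{|I\setminus R|+1}\,\nu_R\otimes\delta_{z|_{I\setminus R}}.$$
Sum out a coordinate $i\in I$. By induction, the terms $R$ and $R\cup\{i\}$ cancel for $R\subsetneq I\setminus\{i\}$, leaving $\nu_{I\setminus\{i\}}$. So the $\nu_I$ are consistent.

Also by induction, for $|I|\le K$ the measure $\nu_I$ is supported on injective tuples with values at most $|I|K$. Take $\nu=\nu_{[n]}$. ∎

Call a function of $(h_1,\dots,h_d)$ *degenerate* if it is a sum of functions each independent of some $h_i$.

**Lemma 8.** Let $V=(\mathbb Z/m)^n$, let $H$ be a finite $\mathbb F_p$-space with $p\mid m$, and let $\alpha:V^d\to H$ be multi-additive. Suppose that for each transposition $\sigma$ of the variables, $\gamma_\sigma=\alpha-\alpha\circ\sigma$ vanishes with probability at least $2^{-r}$.

Then there are a symmetric multi-additive map $\tilde\alpha$ and a partition of $V^d$ into $\exp(r^{O(1)})$ sets, on each of which $\tilde\alpha-\alpha$ agrees with a degenerate function.

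*Proof.* Apply Theorem B to the forms $(h,\chi)\mapsto\chi(\gamma_\sigma(h))$ on $(V/pV)^d\times H^*$. In each product, keep the factor not involving $\chi$. We obtain $r^{O(1)}$ scalar forms with the following property: on any subgroup of $V$ where they all vanish identically, so does every $\gamma_\sigma$.

Let $D=D(m,d)$, $K=d(D+1)$ and $N=K^2$. Apply Corollary 4 in $V^N$. It gives a subgroup $A\le V$ with $r^{O(1)}$ generators and a polynomial $a:V^N\to A^N$ of degree at most $D$, such that every $\gamma_\sigma$ vanishes on the span of $v+a(v)$, for all $v\in V^N$.

Let $e_1,\dots,e_n$ be the standard basis of $V$. For $y\in\{0,\dots,N\}^n$, define $v(y)\in V^N$ and an endomorphism $T_y$ of $V$ by
$$v(y)_j=\sum_{i:\,y_i=j}e_i,\qquad T_ye_i=\begin{cases}e_i+a(v(y))_{y_i}&y_i\ne0,\\0&y_i=0.\end{cases}$$
Fix $\sigma$ and $i_1,\dots,i_d$, and put $R(y)=\gamma_\sigma(T_ye_{i_1},\dots,T_ye_{i_d})$. If $y$ is injective on its support, each nonzero $T_ye_i$ is an entry of $v(y)+a(v(y))$. Hence $R(y)=0$ for such $y$.

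By (P1), $R$ is a sum of functions of at most $K$ coordinates of $y$. Möbius inversion gives
$$R(y)=\sum_{|\operatorname{supp}\rho|\le K}c_\rho\,1[y=\rho\text{ on }\operatorname{supp}\rho],$$
where $c_\rho$ is an alternating sum of the values of $R$ at the restrictions of $\rho$. So $c_\rho=0$ whenever $\rho$ is injective on its support. With $\nu$ from Lemma 7, it follows that $\sum_{y\in[N]^n}\nu(y)R(y)=0$. Therefore
$$\tilde\alpha(h)=\sum_{y\in[N]^n}\nu(y)\,\alpha(T_yh_1,\dots,T_yh_d)$$
is symmetric.

For $y\in[N]^n$, the map $T_y-1$ takes values in $A$. Expanding gives
$$\tilde\alpha(h)-\alpha(h)=\sum_{J\ne\emptyset}\alpha(h_{J^c},\tau_J(h)),\qquad \tau_J(h)=\sum_y\nu(y)\bigotimes_{i\in J}(T_y-1)h_i\in A^{\otimes J}.$$
Partition $V^d$ according to the values of all the $\tau_J$. ∎

A map $\lambda:E\to H$ *respects* the cube $(x+\omega\cdot h)_\omega$ if all its vertices lie in $E$ and $\partial_h\lambda(x)=0$.

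**Proposition 9.** Let $X$ be a finite $m$-group, let $E\subseteq X$, and let $H$ be a finite $\mathbb F_p$-space with $p\mid m$. Suppose $\lambda:E\to H$ respects a proportion $c$ of all $(d+1)$-cubes in $X$. Then $\lambda$ agrees with a polynomial $X\to H$ of bounded degree on a subset of $E$ of $c$-large density. The bounds do not depend on $\dim H$.

*Proof.* Enlarge $m$ so that $p^{d+1}\mid m$, and pull back along a surjection $V=(\mathbb Z/m)^n\to X$. The result for $V$ implies the result for $X$: compose with a polynomial section from (P3), translated by a suitable element of the kernel.

On $V$ we prove the result with degree at most $d$, by induction on $d$. The case $d=0$ is immediate. Below, "large" means $c$-large.

*Step 1: the derivative is affine on lines.* For $h\in V^d$, let $\mu(h)$ be the most frequent value of $\partial_h\lambda(x)$ among those $x$ whose cube lies in $E$. Let $B$ be the set of $h$ for which this value occurs for at least $c|V|/2$ points $x$. Then $B$ has density at least $c/2$.

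A *line* in $V^d$ is obtained by fixing all variables but one. Fix $h_2,\dots,h_d$, and let $B'$ be a subset of $B$ of density $\eta$ in this line. Put $\phi=\partial_{h_2}\cdots\partial_{h_d}\lambda$, where defined.

The pairs $(x,x+h_1)$ with $h_1\in B'$ and $\phi(x+h_1)-\phi(x)=\mu(h)$ form a bipartite graph of density at least $c\eta/2$. Counting its 4-cycles shows that the graph of $\mu|_{B'}$ has at least $(c\eta/2)^4|V|^3$ additive quadruples.

By Theorem A, a coset of some $\Gamma\le V\times H$ with $|\Gamma|\le|V|$ contains $c'|V|$ points of the graph of $\mu|_{B'}$, where $c'=(c\eta/2)^{O(1)}$. The projection $V'$ of $\Gamma$ to $V$ has index at most $1/c'$, and $\Gamma\supseteq pV'\times0$.

So $\Gamma+(pV\times0)$ has order at most $|V|/c'$ and meets $0\times H$ in at most $c'^{-2}$ points. By linear algebra over $\mathbb F_p$, each of its cosets is covered by at most $c'^{-2}$ graphs of affine maps $V\to H$. Thus $\mu$ agrees with an affine map on $c'^3|V|$ points of $B'$.

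Do this in each direction in turn, on all lines where the current set has at least half its average density. We obtain a large set $B_1\subseteq B$ such that, on every line, $\mu|_{B_1}$ is the restriction of an affine map. These affine maps factor through $\bar V=V/pV$.

*Step 2: the derivative is multi-affine.* The map $\mu$ is constant on any box contained in both $B_1$ and a coset of $(pV)^d$. Let $\bar\mu:\bar V^d\to H$ record the most frequent value of $\mu|_{B_1}$ on each coset. By the box count in (C1), there is a large set $B_2\subseteq B_1$ on which $\mu=\bar\mu$. Discarding sparse cosets, we may assume that $B_2$ has large density in every coset it meets.

Choose independent random set-theoretic sections $s_i:\bar V\to V$. For some choice, the set of $\bar h$ with $(s_i(\bar h_i))_i\in B_2$ is large. On this set $\bar\mu$ satisfies the hypothesis of Theorem C. Hence $\mu$ agrees with a multi-affine map on a large subset of $B_2$. Let $\alpha$ be the $d$-linear part of this map.

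By the definition of $B$, we can now fix $x$ and a large set $B_3\subseteq V^d$ on which $x+\sum h_i\in E$ and
$$\lambda(x+h_1+\dots+h_d)=\alpha(h)+b(h),\tag{4}$$
with $b$ degenerate. Here we extend $\lambda$ by zero outside $E$.

*Step 3: symmetry.* Suppose $d\ge2$. Take alternating sums of (4) over boxes in the variables $h_3,\dots,h_d$. By (C1), for a large set of $(h_1,h_2,h_3,h_3',\dots,h_d,h_d')$ we have
$$\alpha(h_1,h_2,h_3'-h_3,\dots,h_d'-h_d)=b_1(h_1)+b_2(h_2)+b_3(h_1+h_2),$$
where the functions $b_i$ may depend on the remaining variables.

Detect this equality by averaging over the characters of $H$, and apply (C3) and Hölder's inequality. It follows that $\alpha-\alpha\circ(12)$ vanishes on a large set. The same holds for every transposition.

By Lemma 8, after passing to a large subset of $B_3$ and changing $b$, we may assume that $\alpha$ in (4) is symmetric.

*Step 4: integration.* For $\mathbf j=(j_1,\dots,j_n)$ with sum $d$, let $e^{\mathbf j}$ be the tuple containing $j_i$ copies of each $e_i$. Put
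$$\Lambda(z)=\sum_{\mathbf j}\alpha(e^{\mathbf j})\prod_i\binom{z_i}{j_i}.$$
This is well defined on $V$, since these binomial coefficients have period $p^d$ modulo $p$. It has degree at most $d$, and $d^d\Lambda=\alpha$.

By (4) and (P1), $(\lambda-\Lambda)(x+\sum h_i)$ agrees with a degenerate function on $B_3$. Every box in $B_3$ therefore gives a $d$-cube respected by $\lambda-\Lambda$. By (C1), these form a large proportion of all $d$-cubes. Apply the induction hypothesis to $\lambda-\Lambda$. ∎

## 5. Correlation with a polynomial of bounded degree

Let $G,f,k,\delta$ be as in Theorem 1. With $\mathcal C$ denoting complex conjugation, define the dual function
$$\mathcal Dg(x)=\mathbb E_{h\in G^{k+1}}\prod_{\omega\ne0}\mathcal C^{|\omega|+1}g(x+\omega\cdot h).$$
Put $f_0=f$ and $f_{i+1}=\mathcal Df_i$. All these functions are 1-bounded, and
$$\|f_i\|_{U^{k+1}}^{2^{k+1}}=\langle f_i,f_{i+1}\rangle\le\|f_{i+1}\|_2,\qquad\|f_{i+1}\|_2^2=\langle f_{i+1},\mathcal Df_i\rangle\le\|f_{i+1}\|_{U^{k+1}}.$$
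So $\|f_M\|_{U^{k+1}}\ge\delta^{O(1)}$ for bounded $M$.

**Lemma 10.** Let $K=kD+1$ and $M\ge2^K$. Let $Y$ be a finite abelian group. Let $\Theta$ be a product of functions $f_M\circ\Psi$ and their conjugates, where each $\Psi:Y\to G$ is a polynomial of degree at most $D$. Then $|\mathbb E\,g\Theta|\le\|g\|_{U^K(Y)}$ for every $g:Y\to\mathbb C$.

*Proof.* We claim that for $s\le k+i$ and fixed $z$, the function $f_i(z+x_1+\dots+x_s)$ is an average of products of 1-bounded functions, each depending on at most $k$ of the $x_l$.

This is trivial for $s\le k$. Otherwise, write $f_i=\mathcal Df_{i-1}$ and substitute $h_l\mapsto h_l-x_l$ for $l\le k+1$. Each factor becomes a translate of $f_{i-1}$, possibly conjugated, evaluated at a sum of at most $s-1$ of the $x_l$. The claim follows by induction on $i$.

By (P1), $\Psi(y_1+\dots+y_K)$ is a sum of at most $2^K$ terms, each depending on at most $D$ of the $y_l$. So $\Theta(y_1+\dots+y_K)$ is an average of products of 1-bounded functions of at most $kD<K$ variables. Apply (C1). ∎

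**Proposition 11.** There is $M=M(k,m)$ such that $|\mathbb E\,f_M\,e(-P)|$ is $\delta$-large for some polynomial $P:G\to\mathbb T$ of bounded degree.

*Proof.* Write $F=f_M$. We will choose integers $2\le N_1\le\dots\le N_{k+1}=N$. Put $T_j=(\mathbb Z/m)^{N_j}$ and $X=G^{N+1}$. For $w=(x,v_1,\dots,v_N)\in X$ and $t\in T_{k+1}$, let
$$L_t(w)=x+\sum_it_iv_i.$$
We prove the following statement for $j=k+1,k,\dots,1$.

> $(*)_j$ There are a polynomial $\psi:X\to X$ of degree at most $D_j$ and an injective affine map $\iota:T_j\to T_{k+1}$ with these properties. The values $\psi(w)-w$ lie in a subgroup of order at most $\exp(N^{O(1)})$. The functions $F_w(t)=F(L_{\iota(t)}(\psi(w)))$ satisfy
> $$\mathbb E_w\|F_w\|_{U^j(T_j)}^{2^j}\ge c_j.$$

The order in which constants are chosen matters. The degrees $D_j$ will depend only on $k$ and $m$, and they determine $M$. The $c_j$ will be $\delta$-large and *independent of all the $N_i$*. The only requirement on the $N_i$ during the induction is $N_j\ge N_{j-1}^C$ for a bounded $C$.

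For $j=k+1$, take $\psi$ and $\iota$ to be the identity and apply (C2) with $h=0$.

Now assume $(*)_j$ with $j\ge2$, and write $T=T_j$ and $c=c_j$.

*Step 1: the dominant frequency is polynomial.* For $y=(w,h)\in Y=X\times T^{j-2}$, let $\phi_y=\Delta_hF_w$. Its Fourier coefficients are $\hat\phi_y(\xi)=\mathbb E_t\,\phi_y(t)e(-\xi\cdot t/m)$. Let $\lambda(y)\in T$ maximise $|\hat\phi_y|$. Since $\mathbb E_y\sum_\xi|\hat\phi_y(\xi)|^4\ge c$, the set
$$E=\{y:|\hat\phi_y(\lambda(y))|^2\ge c/2\}$$
has density at least $c/2$.

For any $E'\subseteq E$ of density $\eta$ in $Y$, we have
$$\mathbb E_{y,s,t}\,1_{E'}(y)\,e(-\lambda(y)\cdot s/m)\,\Delta_s\phi_y(t)\ge c\eta/2.$$
The last factor is a product of copies of $F$ and $\bar F$ composed with polynomials in $(y,s,t)$ of degree at most $D_j+1$. Take $M$ large enough for Lemma 10. By that lemma and monotonicity of the Gowers norms, $1_{E'}(y)e(-\lambda(y)\cdot s/m)$ has $U^K$ norm at least $c\eta/2$ for every $K>k(D_j+1)$.

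Expand this norm and average first over the base point of the cube in $s$. Only cubes respected by $\lambda|_{E'}$ survive. Hence
$$\lambda|_{E'}\text{ respects a proportion at least }(c\eta/2)^{2^K}\text{ of the }K\text{-cubes in }Y.\tag{5}$$

Suppose that $\lambda-\Lambda$ takes values in $qT$ on a $c$-large set $E'\subseteq E$, where $q\mid m$ and $\Lambda:Y\to T$ is a polynomial of bounded degree. This holds initially with $q=1$ and $\Lambda=0$.

If $q<m$, choose a prime $p$ with $pq\mid m$, and use (5) with a bounded $K>\deg\Lambda$. Proposition 9 then applies to $\lambda-\Lambda$, viewed in $qT/pqT$. Lift the resulting polynomial to $qT$ by (P3) and add it to $\Lambda$. This replaces $q$ by $pq$, on a smaller $c$-large set.

After boundedly many steps, $\lambda=\Lambda$ on a $c$-large subset of $E$. So the nonnegative function
$$g(w)=\mathbb E_h|\hat\phi_{w,h}(\Lambda(w,h))|^2$$
has mean at least some $c$-large $c'$. Neither $c'$ nor the degree bound for $\Lambda$ depends on the $N_i$.

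*Step 2: making the frequency independent of $w$.* The map $w\mapsto\Lambda(w,\cdot)$ is a polynomial of bounded degree. By (P2), it takes values in an $m$-group of order $\exp(N^{O(1)})$. Choose a level set
$$S=\{w:\Lambda(w,\cdot)=\Lambda_0\}$$
with $\mathbb E_Sg\ge c'$. Apply Lemma 3 to $g1_S$ with $\varepsilon=1/2$, and put $\psi'(w)=w+a(w)$. Then
$$\mathbb E_{w,t,h,s}\,\Delta_s\Delta_hF_{\psi'(w)}(t)\,e(-\Lambda_0(h)\cdot s/m)\ge c'/2.$$

*Step 3: removing the phase.* Apply Corollary 6 to the polynomial $\Lambda_0(h)\cdot s$ on $T^{j-1}$, with $n=N_{j-1}$. On some part of the partition, the average of $\Delta_s\Delta_hF_{\psi'(w)}(t)$, taken also over $w$ and $t$, has modulus at least $c'/2$. This part is a coset of some $W^{j-1}$ with $W\cong T_{j-1}$.

By (C2), there is $t_0\in T$ with
$$\mathbb E_w\|F_{\psi'(w)}(t_0+\cdot)\|_{U^{j-1}(W)}^{2^{j-1}}\ge c'/2.$$
This proves $(*)_{j-1}$, with $\psi\circ\psi'$ in place of $\psi$, with $\iota$ restricted to $t_0+W$, and with $c_{j-1}=c'/2$.

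*Conclusion.* Choose $N_1=O(\log(2/c_1))$ with $m2^{-N_1}\le c_1/2$, and take each $N_j$ to be a suitable bounded power of $N_{j-1}$. Then $N$ is bounded by a polynomial in $\log(2/\delta)$.

Statement $(*)_1$ says that $\mathbb E_{t,t'}\mathbb E_wF_w(t)\overline{F_w(t')}\ge c_1$. The difference $t-t'$ has order $m$ except with probability at most $c_1/2$. So we can fix such a pair with $|\mathbb E_wF_w(t)\overline{F_w(t')}|\ge c_1/2$.

Put $L=L_{\iota(t)}$ and $L'=L_{\iota(t')}$. Choose $z$ with $z\cdot(\iota(t)-\iota(t'))=1$ in $\mathbb Z/m$. The homomorphism $\sigma:G\to X$ given by
$$\sigma(x)=\big(-(z\cdot\iota(t'))x,\ z_1x,\dots,z_Nx\big)$$
satisfies $L\sigma=\mathrm{id}$ and $L'\sigma=0$.

Write $\psi(w)=w+a(w)$, where $a$ takes values in a subgroup $A$ of order at most $\exp(N^{O(1)})$. Split according to the value of $a(w)$, and expand its indicator in characters of $A$. We find $a_0\in A$ and a homomorphism $\chi:A\to\mathbb T$ with
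$$\big|\mathbb E_w\,F(L(w+a_0))\,\overline{F(L'(w+a_0))}\,e(\chi(a(w)))\big|\ge\frac{c_1}{2|A|}.$$
Replace $w$ by $w+\sigma(x)$, average over $x\in G$, and fix a suitable $w$. The second factor is now constant. So a translate of $F$ has $\delta$-large correlation with the phase of the bounded-degree polynomial $x\mapsto-\chi(a(w+\sigma(x)))$. ∎

## 6. Proof of Theorem 2

### Data and models

A *datum* on an $m$-group $X$ is a polynomial $\xi:\operatorname{Hom}(Z,X)\to H$ with $\xi(0)=0$. Here $Z$ is an $m$-group of bounded order, and $H$ is a finite abelian group of bounded exponent. The datum has *size* $r$ if $|H|\le2^r$. When $Z=\mathbb Z/m$, a datum is just a polynomial on $X$ vanishing at $0$.

Fix $Z,H,d$, and let $\mathcal A(X)$ be the group of such data of degree at most $d$. A homomorphism $\phi:X'\to X$ induces a pullback, $(\phi^*\xi)(z)=\xi(\phi\circ z)$. For an $m$-group $W$ of bounded order, $\log|\mathcal A(W)|=O(r)$. The map $u\mapsto u^*\xi$ is a polynomial $\operatorname{Hom}(W,X)\to\mathcal A(W)$ of degree at most $d$.

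If $X=\bigoplus_iX_i$, let $\pi_R$ be the projection onto $X_R=\bigoplus_{i\in R}X_i$. By (P1),
$$\xi=\sum_{1\le|I|\le d}\xi_I,\qquad\xi_I=\sum_{R\subseteq I}(-1)^{|I\setminus R|}\pi_R^*\xi.\tag{6}$$
The term $\xi_I$ depends only on the components in $I$, and vanishes if any of them is zero. So the sum is finite at every point.

Let $U^\infty=\bigoplus_{i\in\mathbb N}U$. A datum on $U^\infty$ is *quasisymmetric* if, for finite $I\subset\mathbb N$, its restriction to $U^I\cong U^{|I|}$ depends only on $|I|$. The identification here preserves the order of the coordinates.

Let $\xi$ be a datum of size $r$ on a finite $m$-group $G$. A *model* of $\xi$ consists of:

- a finite $m$-group $U$ with $\log|U|\le r^{O(1)}$;
- a homomorphism $\ell:G\to U^\infty$;
- a quasisymmetric $\xi^+\in\mathcal A(U^\infty)$ with $\ell^*\xi^+=\xi$.

The model is *$W$-faithful* if for every homomorphism $\phi^+:W\to U^\infty$ there is a homomorphism $\phi:W\to G$ with $(\phi^+)^*\xi^+=\phi^*\xi$. This property passes to direct summands of $W$.

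**Proposition 12.** For every $m$-group $W$ of bounded order, every datum of degree at most $d$ on $G$ has a $W$-faithful model.

The case $d=0$ is trivial. The inductive step rests on the next lemma.

**Lemma 13.** Assume Proposition 12 in degree $d-1$. Let $W$ be an $m$-group of bounded order that has every $m$-group with at most $d$ generators as a direct summand. Let $\xi\in\mathcal A(G)$ have size $r$, and let $\Gamma\le\mathcal A(W)$. Suppose that
$$u^*\xi\bmod\Gamma=\Phi(\theta(u))\qquad(u\in\operatorname{Hom}(W,G)),$$
where $\Phi$ is any function and $\theta:\operatorname{Hom}(W,G)\to H'$ is a datum of degree less than $d$ and size $r^{O(1)}$.

Then $\xi$ has a model such that
$$u^*\xi^+\bmod\Gamma=\Phi(\theta^+(u))\qquad(u\in\operatorname{Hom}(W,U^\infty)),$$
where $\theta^+$ has degree less than $d$ and takes only values taken by $\theta$.

*Proof.* Take a $W^{d+2}$-faithful model $(U_1,\ell_1,\theta^+)$ of $\theta$. By faithfulness, every value of $\theta^+$ is a value of $\theta$. Put $X=U_1^\infty$ and $\Xi=\Phi\circ\theta^+$.

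Let $W'$ be a direct summand of $W^{d+2}$, and let $\phi^+:W'\to X$ be a homomorphism. Faithfulness gives $\phi:W'\to G$ with
$$\Xi(\phi^+u)=u^*\phi^*\xi\bmod\Gamma\qquad(u\in\operatorname{Hom}(W,W')).\tag{7}$$
Any $d+2$ elements of $\operatorname{Hom}(W,X)$ factor through a single $\phi^+:W^{d+2}\to X$. So (7) shows that $\Xi$ is a polynomial of degree at most $d$, with $\Xi(0)=0$.

*Lifting $\Xi$.* Decompose $U_1$, and hence $X$, into cyclic groups. For each set $I$ of at most $d$ cyclic factors, let $\phi_I:X_I\to G$ satisfy (7) for the inclusion $X_I\to X$. Since $\theta^+$ is quasisymmetric, we can use the same $\phi_I$ for sets $I$ related by an order-preserving relabelling of the copies of $U_1$. Then
$$\eta=\sum_{1\le|I|\le d}\ \sum_{R\subseteq I}(-1)^{|I\setminus R|}(\phi_I\pi_R)^*\xi$$
is a pointwise finite sum and defines a quasisymmetric element of $\mathcal A(X)$. By (7), and by (6) applied to $\Xi$,
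$$u^*\eta\bmod\Gamma=\sum_I\sum_{R\subseteq I}(-1)^{|I\setminus R|}\,\Xi(\pi_Ru)=\Xi(u).$$

*The remainder.* For any $m$-group $Y$, let
$$\mathcal B(Y)=\{\zeta\in\mathcal A(Y):u^*\zeta\in\Gamma\text{ for all }u\in\operatorname{Hom}(W,Y)\}.$$
These subgroups are preserved by pullback. Since $\ell_1^*\theta^+=\theta$, the datum $\zeta=\xi-\ell_1^*\eta$ lies in $\mathcal B(G)$.

Apply (6) to $\zeta$ and a cyclic decomposition of $G$. Each projection $\pi_I$ with $|I|\le d$ factors through $W$. Hence each $\zeta_I=\pi_I^*\zeta_I$ is the pullback of an element of $\mathcal B(W)$.

Let $z_1,\dots,z_\rho$ generate $\mathcal B(W)$, with $\rho=O(r)$. We can then write $\zeta$ as a finite sum
$$\zeta=\sum_tv_t^*z_{b(t)},\qquad v_t\in\operatorname{Hom}(G,W).$$
No bound on the number of terms is needed.

Put $U_2=W^\rho$, and let $\mathrm{pr}_{t,b}:U_2^\infty\to W$ be the coordinate projections. Then
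$$\zeta^+=\sum_{t\in\mathbb N}\sum_{b\le\rho}\mathrm{pr}_{t,b}^*z_b$$
is quasisymmetric and lies in $\mathcal B(U_2^\infty)$. Let $\ell_2:G\to U_2^\infty$ have coordinate $v_t$ in position $(t,b(t))$ and zero elsewhere. Then $\ell_2^*\zeta^+=\zeta$.

Take $U=U_1\oplus U_2$, $\ell=(\ell_1,\ell_2)$ and $\xi^+=\eta+\zeta^+$, with $\theta^+$ depending only on the $U_1$ coordinates. ∎

*Proof of Proposition 12.* Enlarge $W$ so that Lemma 13 applies. Let $Q(u)=u^*\xi$ on $\operatorname{Hom}(W,G)$. By Corollary 4, each value of $Q$ has probability at least $\rho=\exp(-r^{O(1)})$.

Let $\Gamma$ be the common kernel of the homomorphisms $\chi:\mathcal A(W)\to\mathbb T$ with $|\mathbb E\,e(\chi Q)|\ge\rho/4$. For $z\in\Gamma$, Fourier inversion gives
$$|\Pr(Q=y+z)-\Pr(Q=y)|\le\rho/2.$$
So the image of $Q$ is a union of cosets of $\Gamma$.

The subgroup $\Gamma$ is already the common kernel of $O(r)$ of these $\chi$. Apply Corollary 5 to each corresponding $\chi Q$. It follows that $Q\bmod\Gamma$ is a function of a datum of degree less than $d$ and size $r^{O(1)}$.

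Lemma 13 now gives a model in which every $u^*\xi^+$ is congruent modulo $\Gamma$ to a value of $Q$. It is therefore itself a value of $Q$, which is the required faithfulness. ∎

### Deduction of Theorem 2

Assume $P(0)=0$, and regard $P$ as a datum with $Z=\mathbb Z/m$, $H=m^{-K}\mathbb Z/\mathbb Z$ and $d=K$.

*Step 1: a model with uniformly large norm.* We have $\mathbb E\,e(d^KP)=\|e(P)\|_{U^K}^{2^K}$. By Corollary 5, $d^KP$ is a function of $r^{O(1)}$ polynomials of degree less than $K$ on $G^K$.

Take $W$ as in Lemma 13, and let $\Gamma\le\mathcal A(W)$ consist of the polynomials of degree less than $K$. The class $u^*P\bmod\Gamma$ is determined by the boundedly many values $d^KP(uw_1,\dots,uw_K)$ with $w_i\in W$. So Lemma 13 applies. It gives a model $(U,\ell,P^+)$ and a polynomial $\theta^+$ with values in a finite group $H'$.

The group $(\mathbb Z/m)^K$ is a summand of $W$. Hence $d^KP^+(h)$ is a function of an $H'$-valued polynomial of degree less than $K$ in $h=(h_1,\dots,h_K)$. By Fourier expansion on $H'$, for every $L$ the function $e(d^KP^+)$ on $(U^L)^K$ has correlation at least $1/|H'|$ with a polynomial phase of degree less than $K$.

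Such a polynomial is degenerate, by (P1). So (C1) gives
$$\|e(P^+)\|_{U^K(U^L)}\ge1/|H'|\qquad\text{for every }L.\tag{8}$$

*Step 2: an exact identity.* Let $\mathcal Q$ be the group of quasisymmetric polynomials $U^\infty\to\mathbb T$ of degree less than $K$ that vanish at $0$. We claim that $P^+$ is a function of the members of $\mathcal Q$.

Keep $U$ and $P^+$ fixed, and let $L$ grow. By (8) and Theorem D, there is a polynomial $R$ of degree less than $K$ on $U^L$ with $|\mathbb E\,e(P^+-R)|$ bounded below independently of $L$. Apply Corollary 5 to $P^+-R$. It follows that $P^+|_{U^L}$ is a function of a polynomial $R_L:U^L\to H''$ of degree less than $K$. Here $R_L(0)=0$, and the finite group $H''$ does not depend on $L$.

Fix $n\ge K$. By Ramsey's theorem, for large $L$ there is an $n$-element set $I\subseteq[L]$ such that, for $J\subseteq I$ with $|J|<K$, the restriction of $R_L$ to $U^J$ depends only on $|J|$. By (6), $R_L$ on $U^I\cong U^n$ is then the restriction of a quasisymmetric polynomial of degree less than $K$.

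Since $P^+$ is quasisymmetric, its restrictions to $U^I$ and to $U^n$ coincide. So if all members of $\mathcal Q$ agree at two points of $U^n$, then $P^+$ agrees there too. As $n$ is arbitrary, the claim follows.

*Step 3: counting.* By (6), a member of $\mathcal Q$ is determined by its restriction to $U^{K-1}$. By (P2) and the bound $\log|U|\le r^{O(1)}$, the group $\mathcal Q$ has $r^{O(1)}$ generators. The polynomial $P=P^+\circ\ell$ is a function of their pullbacks along $\ell$. ∎

The constant in Theorem D affected only how large $L$ had to be in Step 2.

## 7. Proof of Theorem 1

We induct on $k$. The case $k=0$ is trivial, since $\|f\|_{U^1}=|\mathbb Ef|$.

By Proposition 11, $|\mathbb E\,f_M\,e(-P)|$ is $\delta$-large for a polynomial $P$ of bounded degree $K$. Suppose $K>k$. Since $f_M$ is a dual function, the Gowers–Cauchy–Schwarz inequality gives
$$|\mathbb E\,f_M\,e(-P)|\le\|e(P)\|_{U^{k+1}}\le\|e(P)\|_{U^K}.$$
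By Theorem 2, $P$ is a function of $O(\log^{O(1)}(2/\delta))$ polynomials of degree less than $K$. After subtracting constants, each takes values in $m^{-K}\mathbb Z/\mathbb Z$. Fourier expansion in these values shows that $f_M$ has $\delta$-large correlation with a polynomial phase of degree less than $K$. After boundedly many repetitions, we have $\deg P\le k$.

It remains to pass from $f_M$ back to $f$. Suppose that $i\ge1$, $\deg P\le k$, and $|\mathbb E\,f_i\,e(-P)|$ is $\delta$-large. Put $g=f_{i-1}e(-P)$. Because $\deg P\le k$, we have $\mathcal Dg=f_i\,e(-P)$.

In the average $\mathbb E\,\mathcal Dg$, fix $h_1$. What remains is a $U^k$ Gowers inner product of 1-bounded functions, one of which is a translate of $g$. Hence
$$\|g\|_{U^k}\ge|\mathbb E\,\mathcal Dg|=|\mathbb E\,f_i\,e(-P)|.$$
By the induction hypothesis, $g$ has $\delta$-large correlation with a polynomial phase of degree at most $k-1$. So $f_{i-1}$ has $\delta$-large correlation with a polynomial phase of degree at most $k$.

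Applying this for $i=M,M-1,\dots,1$ proves the theorem for $f_0=f$. ∎

## References

- [BCEIP] P. Beame, S. Cook, J. Edmonds, R. Impagliazzo, T. Pitassi, *The relative complexity of NP search problems*, J. Comput. System Sci. 57 (1998).
- [BTZ] V. Bergelson, T. Tao, T. Ziegler, *An inverse theorem for the uniformity seminorms associated with the action of $\mathbb F_p^\infty$*, Geom. Funct. Anal. 19 (2010).
- [BV] A. Bogdanov, E. Viola, *Pseudorandom bits for polynomials*, SIAM J. Comput. 39 (2010).
- [CGS1] P. Candela, D. González-Sánchez, B. Szegedy, *Free nilspaces, double-coset nilspaces, and Gowers norms*, arXiv:2305.11233.
- [CGS2] P. Candela, D. González-Sánchez, B. Szegedy, *A proof of the Jamneshan–Tao conjecture by embedding nilspaces in nilmanifolds*, arXiv:2611.17567.
- [GGMT] W. T. Gowers, B. Green, F. Manners, T. Tao, *Marton's conjecture in abelian groups with bounded torsion*, arXiv:2404.02244.
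- [GM] W. T. Gowers, L. Milićević, *An inverse theorem for Freiman multi-homomorphisms*, arXiv:2002.11667.
- [Go] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001).
- [GP] B. Green, S. Peluse, *A polynomial inverse theorem for the $U^4(\mathbf F_p^n)$-norm*, arXiv:2612.13906.
- [GT] B. Green, T. Tao, *An inverse theorem for the Gowers $U^3(G)$ norm*, Proc. Edinb. Math. Soc. 51 (2008).
- [HK] B. Host, B. Kra, *Nonconventional ergodic averages and nilmanifolds*, Ann. of Math. 161 (2005).
- [Ja] O. Janzer, *Polynomial bound for the partition rank vs the analytic rank of tensors*, Discrete Anal. (2020), arXiv:1902.11207.
- [JST] A. Jamneshan, O. Shalom, T. Tao, *Polynomial towers and inverse Gowers theory for bounded-exponent groups*, arXiv:2601.00961.
- [JT] A. Jamneshan, T. Tao, *The inverse theorem for the $U^3$ Gowers uniformity norm on arbitrary finite abelian groups: Fourier-analytic and ergodic approaches*, arXiv:2112.13759.
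- [KL] T. Kaufman, S. Lovett, *Worst case to average case reductions for polynomials*, FOCS 2008.
- [LSS] J. Leng, A. Sah, M. Sawhney, *Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm*, arXiv:2402.17995.
- [M1] L. Milićević, *Polynomial bound for partition rank in terms of analytic rank*, Geom. Funct. Anal. 29 (2019).
- [M2] L. Milićević, *Approximately symmetric forms far from being exactly symmetric*, Combin. Probab. Comput. 32 (2023).
- [M3] L. Milićević, *Quantitative inverse theorem for Gowers uniformity norms $U^5$ and $U^6$ in $\mathbb F_2^n$*, Canad. J. Math. 76.
- [M4] L. Milićević, *General inverse theory for the $U^4$ norm*, arXiv:2601.01682.
- [M5] L. Milićević, *A quasipolynomial inverse theorem for the $U^k(\mathbb F_p^n)$ norm in the high characteristic*, arXiv:2609.33733.
- [TZ] T. Tao, T. Ziegler, *The inverse conjecture for the Gowers norm over finite fields in low characteristic*, Ann. Comb. 16 (2012).
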